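\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[text={156mm,246mm},centering]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{remarks*}{Remarks}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Mon}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\Hc}{\mathrm{H}_c}
\newcommand{\un}[1]{\langle #1\rangle}

\title{Piatetski-Shapiro primes in function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
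We prove the Piatetski-Shapiro prime number theorem in $\Fq[t]$, with a power saving, for every non-integral rational exponent $c=a/b>1$, provided that the characteristic exceeds $a$ and $q$ is large in terms of $c$. The field is fixed and may be a prime field. The variable can be restricted to primes, and finitely many fractional powers with distinct exponents are simultaneously prime with the expected frequency. The proof combines a dimension estimate for a singular locus with an exponential bound for twisted Betti numbers. The case of small $q$ remains open.
\end{abstract}

\maketitle

\section{Introduction}

For every non-integral $c>1$, the sequence $\lfloor n^c\rfloor$ is expected to contain about $X/(c\log X)$ primes with $n\le X$. This is known only for $c$ close to $1$. In this paper we establish the corresponding statement for polynomials over a fixed large finite field, with no upper limit on the exponent.

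The count is governed by a complete intersection carrying an action of a product of symmetric groups. We need two facts about it. Its singular locus is small, which removes most of the high degree cohomology. The relevant isotypic parts of the remaining cohomology have only exponential dimension, which allows $q$ to stay fixed as the degree grows.

For one exponent we obtain a fully explicit estimate (\ref{thm:one}). For several exponents we obtain a prime tuples theorem (\ref{thm:tuples}). Both depend on a general bound for Betti numbers (\ref{thm:betti}).

\subsection{Primes represented by one fractional power}

Let $q$ be a power of a prime $p$, and let $\Mon_n$ be the affine space of monic polynomials of degree $n$ in $t$. Write $[\xi]$ for the polynomial part of $\xi\in\Fq(\!(1/t)\!)$. For $c=a/b$ with $p\nmid b$ and $f\in\Mon_n(\Fq)$, put
\[
f^c=t^{\lfloor cn\rfloor}\,(f/t^n)^c,
\]
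where the last factor is given by the binomial series. If $b\mid n$, this is the $b$-th root of $f^a$ with leading coefficient $1$. The rounding serves only to include the other degrees. Let $\Lambda$ and $\mu$ be the von Mangoldt and M\"obius functions of $\Fq[t]$.

\begin{theorem}[See \S\ref{sec:proof-one}]\label{thm:one}
Let $c=a/b>1$ be in lowest terms, with $b\ge2$ and $p>a$. Put
\[
C=(8a+2)(8b+2)^c,\qquad \kappa=\frac12+\frac a{2p}.
\]
For all $n\ge1$ and all $\beta\in1+t^{-1}\Fq[\![1/t]\!]$, each of the quantities
\[
\sum_f\Lambda([\beta f^c])-q^n,\qquad
\sum_f\Lambda(f)\Lambda([\beta f^c])-q^n,\qquad
\sum_f\mu([\beta f^c]),
\]
where $f$ runs over $\Mon_n(\Fq)$, has absolute value at most $C^nq^{(n+\kappa n+1)/2}$. If $p>ab$, the same holds with $\kappa=1/b+a/p$.
\end{theorem}

This saves a power of $q^n$ once $q>C^{4(a+1)}$, or once $q>C^8$ if $p>2a$. For $c=3/2$ it does so in $\mathbb F_p[t]$ for every prime $p>10^{14}$. As $p$ grows, the exponent of $q^n$ in the error term tends to $\frac12+\frac1{2b}$. After removing prime powers we get the following.

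\begin{corollary}[See \S\ref{sec:proof-tuples}]\label{cor:ps}
For $c=a/b$ as above there are $q_0$ and $\eta>0$, depending only on $c$, such that for $p>a$ and $q\ge q_0$ we have, as $n\to\infty$,
\begin{align*}
\#\{f\in\Mon_n(\Fq): [f^c]\text{ is irreducible}\}
&=\frac{q^n}{\lfloor cn\rfloor}+O(q^{(1-\eta)n}),\\
\#\{f\in\Mon_n(\Fq): f\text{ and }[f^c]\text{ are irreducible}\}
&=\frac{q^n}{n\lfloor cn\rfloor}+O(q^{(1-\eta)n}).
\end{align*}
In particular, for each $c$ both formulas hold in $\mathbb F_p[t]$ for all but finitely many $p$.
\end{corollary}

Over the integers, Piatetski-Shapiro \cite{PS} proved the analogue of the first asymptotic for $c<12/11$. Rivat and Sargos \cite{RS} reached $c<2817/2426=1.1611\ldots$, a range slightly extended in \cite{GGL}. Rivat and Wu \cite{RW} gave a lower bound of the right order for $c<243/205$, and Leitmann and Wolke \cite{LW} treated almost all $c\in(1,2)$. The second problem goes back to Balog \cite{Bal}. To our knowledge it is open over $\mathbb Z$ for every specific $c>1$; see \cite{ZLLZ} for a result with almost primes and $c$ very near $1$.

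For fixed $q$, Sawin and Shusterman counted twin primes and prime values of quadratic polynomials when $q$ is large in terms of $p$ \cite{SSa,SSb}. Gou, Wang and Xu \cite{GWX} counted prime pairs for all large odd $q$. We know of no earlier result on fractional powers in $\Fq[t]$.

\begin{remarks*}
\begin{enumerate}[wide,label=(\alph*)]
\item Some condition on $p$ is necessary. If $p\mid a$ and $b\mid n$, then $[f^c]$ is always a $p$-th power. We do not claim that $p>a$ is the weakest possible condition.
\item Put $N=\lfloor cn\rfloor$. One can detect the relation $g=[f^c]$ with short interval characters and apply the Riemann hypothesis to each character. The resulting error term is at least $q^{(n+N)/2}$, which is larger than the main term for every $c>1$.
\end{enumerate}
\end{remarks*}

\subsection{Simultaneous prime values}

Fix integers $2\le b<a_1<\dots<a_r=a$, with no $a_i$ divisible by $b$, and put $c_i=a_i/b$. Consider the functions
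\[
\varphi_i(x)=\sum_{j=0}^{a_i}\gamma_{ij}\,x^{j/b},
\qquad \gamma_{ij}\in\Fq(\!(1/t)\!),\quad \gamma_{i,a_i}\ne0 .
\]
For large $n$ and $f\in\Mon_n(\Fq)$, the polynomial $[\varphi_i(f)]$ has degree $N_i=\lfloor c_in\rfloor+\deg\gamma_{i,a_i}$.

\begin{theorem}[See \S\ref{sec:proof-tuples}]\label{thm:tuples}
There are $q_0$ and $\eta>0$, depending only on $a$, such that for $p>a$ and $q\ge q_0$ we have, as $n\to\infty$,
\[
\#\{f\in\Mon_n(\Fq):[\varphi_1(f)],\dots,[\varphi_r(f)]\text{ are irreducible}\}
=\frac{q^n}{N_1\cdots N_r}+O(q^{(1-\eta)n}).
\]
If $f$ is also required to be irreducible, the same holds with the main term divided by $n$.
\end{theorem}

For example, $f$, $[f^{3/2}]$, $[f^{5/2}]$ and $[f^{7/2}]$ are all irreducible for infinitely many $f\in\mathbb F_p[t]$ when $p$ is large. There is no singular series, and there is no Diophantine condition on the $\gamma_{ij}$. The hypothesis that the leading exponents are distinct and non-integral is essential to our proof.

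\subsection{Betti numbers of factorization sheaves}

Let $n_1,\dots,n_s$ be positive integers, and put
\[
M=\sum n_i,\qquad A=\prod\Mon_{n_i},\qquad G=\prod S_{n_i}.
\]
Each representation $\rho$ of $G$ defines a sheaf $\F_\rho$ on $A$, recalled in \S\ref{sec:sheaves}. Write $B_c(V,\F)=\sum_i\dim\Hc^i(V;\F)$.

\begin{theorem}[See \S\ref{sec:proof-betti}]\label{thm:betti}
Let $D_1,\dots,D_s$ be positive integers. Let $V\subset A$ be the zero locus of $m\ge1$ polynomials, each of degree at most $D_i$ in the coordinates of $\Mon_{n_i}$. If $\dim V=M-m$, then
\[
B_c(V,\F_\rho)\le\dim\rho\cdot\prod_{i=1}^s(2sD_i+1)^{n_i}.
\]
\end{theorem}

\begin{remarks*}
\begin{enumerate}[wide,label=(\alph*)]
\item The bounds for constant coefficients due to Katz \cite{Kat01} and to Wan and Zhang \cite{WZ} can be applied to the cover of $V$ on which the roots are ordered. They give $M^{O(M)}$, which is too large when $q$ is fixed. Exponential bounds were obtained by Sawin \cite{Saw24} for progressions to squarefree moduli, using characteristic cycles, and in \cite{GWX} for the sign coefficients arising from prime pairs.
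\item We reduce Theorem~\ref{thm:betti} to general equations by weak Lefschetz and specialization, as Wan and Zhang \cite[\S4]{WZ} do for constant coefficients. The additional step is a formula for the Euler characteristic in terms of the character of $\rho$ (Lemma~\ref{lem:euler}).
\item The use of complete intersections in the space of ordered roots is due to Hast and Matei \cite{HM} and to Sawin \cite{Saw21}. The logarithmic derivative in Lemma~\ref{lem:strata} is adapted from \cite[Lemma~2.3]{Saw21}. For several exponents we lower the exponents one step at a time by passing to tangent spaces. This plays the role of van der Corput differencing. Tangent spaces are also used to bound singular loci in \cite{SawW}.
\end{enumerate}
\end{remarks*}

\subsection*{Organization}
Section~\ref{sec:prelim} fixes notation and states the results that we quote. Theorem~\ref{thm:betti} is proved in \S\ref{sec:betti}. In \S\ref{sec:sing} we bound the singular loci, and in \S\ref{sec:primes} we count primes.

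\section{Notation and background}\label{sec:prelim}

Let $k$ be an algebraic closure of $\Fq$. Fix a prime $\ell\ne p$ and an isomorphism $\Ql\simeq\mathbb C$. Cohomology and dimensions are always taken over $k$.

\subsection{Power series and point counts}\label{sec:series}

Put $u=1/t$. For $f=t^n+f_1t^{n-1}+\dots+f_n$ with roots $x_1,\dots,x_n$, let
\[
\un f=1+f_1u+\dots+f_nu^n=\prod_\alpha(1-x_\alpha u).
\]
Let $c\in\mathbb Z_{(p)}$. The coefficient of $u^j$ in $\un f^c$ is a polynomial in $f_1,\dots,f_n$ and is homogeneous of degree $j$ in the roots. For $1\le j\le n$ it is $cf_j$ plus a polynomial in $f_1,\dots,f_{j-1}$. If $p\nmid b$, the $b$-th power map is an automorphism of the group of series with constant term $1$ modulo any power of $u$.

For $\xi\in k(\!(1/t)\!)$, put $\{\xi\}=\xi-[\xi]$, and let $\operatorname{res}\xi$ be the coefficient of $t^{-1}$.

We use the following standard consequence of B\'ezout's inequality. A closed subset of $\Aff^M$ of dimension at most $d$, defined by polynomials of degree at most $D$, has at most $D^Mq^d$ points over $\Fq$.

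\subsection{Factorization sheaves}\label{sec:sheaves}

Let $\pi\colon\Aff^M\to A$ send ordered roots to monic polynomials. This is the quotient by $G$. Define
\[
\F_\rho=(\pi_*\Ql\otimes\rho)^G .
\]
Since $\pi$ is finite, $\F_\rho[M]$ is perverse. For a closed subset $V\subset A$,
\begin{equation}\label{eq:isotypic}
\Hc^i(V;\F_\rho)=\bigl(\Hc^i(\pi^{-1}V;\Ql)\otimes\rho\bigr)^G .
\end{equation}
Let $F_\rho$ be the trace function of $\F_\rho$. For an external tensor product, it is the product of the trace functions of the factors. On $\Mon_n(\Fq)$ we have \cite[Lemmas~3.5 and~3.6]{Saw21}
\begin{equation}\label{eq:functions}
\mu=(-1)^nF_{\mathrm{sgn}},\qquad
\Lambda=\sum_{i=0}^{n-1}(-1)^iF_{\wedge^i\mathrm{std}},
\end{equation}
where $\mathrm{std}$ is the standard representation of dimension $n-1$. The representations $\wedge^i\mathrm{std}$ have total dimension $2^{n-1}$, and only the one with $i=0$ has nonzero invariants.

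\subsection{Results on cohomology}

The first statement is Artin's vanishing theorem together with a standard consequence; see \cite[\S4.1]{BBD} and \cite[Lemma~2.1.1]{WZ}.

\begin{lemma}\label{lem:artin}
Let $K\in{}^{\mathrm p}D^{\ge0}(Y)$, and let $X\subset Y$ be the zero locus of $e$ functions. Then $K|_X[-e]\in{}^{\mathrm p}D^{\ge0}(X)$. If $X$ is affine, then $\Hc^i(X;K)=0$ for $i<-e$.
\end{lemma}

The second is Deligne's weak Lefschetz theorem \cite[Corollary~A.5]{Kat93}, in the form with compact supports given in \cite[Lemma~2.3.3]{WZ}.

\begin{lemma}\label{lem:lefschetz}
Let $X$ be a locally closed subvariety of a projective space with $\dim X\le d$, and let $\F$ be a constructible sheaf on $X$. For a general hyperplane $H$ there are maps
\[
\Hc^{i-2}(X\cap H;\F)(-1)\longrightarrow\Hc^i(X;\F)
\]
which are surjective for $i=d+1$ and bijective for $i>d+1$.
\end{lemma}

The third is the semicontinuity lemma of Wan and Zhang.

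\begin{lemma}[{\cite[Lemma~3.1]{WZ}}]\label{lem:special}
Let $\mathcal V\to\Aff^1$ be an affine morphism, and let $K\in{}^{\mathrm p}D^{\ge0}(\mathcal V)$. Then
\[
\dim\Hc^{-1}(\mathcal V_0;K)\le\dim\Hc^{-1}(\mathcal V_\tau;K)
\]
for all but finitely many $\tau\in k$.
\end{lemma}

The last is Sawin's affine version of a theorem of Katz \cite[Appendix]{Hoo}.

\begin{lemma}[{\cite[Lemma~2.4]{Saw21}}]\label{lem:vanishing}
Let $\overline X$ be a complete intersection of dimension $d$ in a projective space, let $D$ be a hyperplane section, and put $X=\overline X\smallsetminus D$. Suppose that $\overline X$ is smooth, and $D$ is a smooth divisor, outside a closed set of dimension at most $\delta\le d-2$. Then $\Hc^i(X;\Ql)=0$ for $d+\delta+1<i<2d$, and $\Hc^{2d}(X;\Ql)=\Ql(-d)$.
\end{lemma}

\section{Betti numbers of factorization sheaves}\label{sec:betti}

We keep the notation of Theorem~\ref{thm:betti}. Regard $\PP^n$ as the space of binary forms of degree $n$ up to scalars, so that $A$ is open in $\prod\PP^{n_i}$. The permitted equations form the very ample linear system
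\[
W=\mathrm H^0\Bigl(\prod\PP^{n_i},\mathcal O(D_1,\dots,D_s)\Bigr).
\]
For $1\le e\le M$, let $V_e\subset A$ be the zero locus of a general member of $W^e$. By constructibility, its Betti numbers with coefficients in $\F_\rho$ are constant on a dense open subset of $W^e$. Put
\[
b_e(\rho)=\dim\Hc^{M-e}(V_e;\F_\rho),\qquad \chi_e(\rho)=\chi_c(V_e;\F_\rho).
\]

\subsection{General equations}

Bertini's theorem can fail for finite maps in characteristic $p$, so we check the case that we need.

\begin{lemma}\label{lem:bertini}
For $1\le i\le s$, let $(\lambda_{ij})_j$ be a finite sequence of nonnegative integers with sum $n_i'$. Let
\[
\varpi\colon Y=\prod_{i,j}\PP^{\lambda_{ij}}\longrightarrow\prod_i\PP^{n_i'}
\]
be multiplication of forms. The pullbacks of $e$ general sections of $\mathcal O(D_1,\dots,D_s)$ define a subscheme of $Y$ which is empty or smooth of codimension $e$.
\end{lemma}

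\begin{proof}
Consider one factor, and a point $(f_j)$ with product $f$. The image of the differential is the space
\[
f\cdot\sum_j\mathrm H^0\bigl(\PP^1,\mathcal O(\operatorname{div}f_j)\bigr)\quad\text{modulo } k\cdot f .
\]
For each root of $f$, the sum contains a function whose only pole is a simple pole at that root. So the rank of $d\varpi$ is at least the sum, over $i$, of the number of distinct roots of the $i$-th product. Hence the locus $Y_\nu$ where the rank equals $\nu$ has dimension at most $\nu$.

Fix $y\in Y_\nu$. By very ampleness, the $1$-jets of the sections at $\varpi(y)$ are arbitrary. Consider the $e$-tuples whose pullbacks vanish at $y$ and have dependent differentials there. They have codimension $e+(\nu-e+1)$ if $e\le\nu$, and codimension $e$ if $e>\nu$. In both cases the codimension exceeds $\dim Y_\nu$. Thus a general tuple has this property at no point of $Y$.
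\end{proof}

For $\sigma=(\sigma_1,\dots,\sigma_s)\in G$, define
\[
P_\sigma(z)=\prod_{i=1}^s\ \prod_{\theta\text{ a cycle of }\sigma_i}\bigl(1+|\theta|D_iz\bigr),
\]
where $|\theta|$ is the length of the cycle and fixed points are included. Let $T_e\colon\mathbb Q[z]\to\mathbb Q$ be the linear map sending $z^d/d!$ to the coefficient of $H^d$ in $(H/(1+H))^e$. That coefficient is $(-1)^{d-e}\binom{d-1}{e-1}$ if $d\ge e$, and $0$ otherwise.

\begin{lemma}\label{lem:euler}
We have
\[
\chi_e(\rho)=\frac1{|G|}\sum_{\sigma\in G}\operatorname{tr}\rho(\sigma)\,T_e(P_\sigma).
\]
\end{lemma}

\begin{proof}
Put $L_n(z)=\sum_d\binom nd z^d/d!$. Then
\[
\sum_{n\ge0}L_n(z)x^n=\frac1{1-x}\exp\Bigl(\frac{zx}{1-x}\Bigr)
=\exp\Bigl(\sum_{j\ge1}(1+jz)\frac{x^j}j\Bigr).
\]
The cycle index formula therefore gives
\begin{equation}\label{eq:cycle}
L_n(z)=\frac1{n!}\sum_{\sigma\in S_n}\ \prod_{\theta\text{ a cycle of }\sigma}(1+|\theta|z).
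\end{equation}

Both sides of the lemma are linear in the character of $\rho$, and the permutation characters of Young subgroups span the class functions. So we may take $\rho=\operatorname{Ind}_{G'}^G1$ with $G'=\prod_{i,j}S_{\lambda_{ij}}$, where $\lambda_{ij}\ge1$ and $\sum_j\lambda_{ij}=n_i$. By Frobenius reciprocity and \eqref{eq:cycle}, the right side is then
\begin{equation}\label{eq:young}
T_e\Bigl(\prod_{i,j}L_{\lambda_{ij}}(D_iz)\Bigr).
\end{equation}

The left side is the Euler characteristic of the inverse image of $V_e$ in $\prod\Mon_{\lambda_{ij}}\subset Y=\prod\PP^{\lambda_{ij}}$. We compute it by inclusion and exclusion over the hyperplanes at infinity. For $\epsilon=(\epsilon_{ij})$ with entries in $\{0,1\}$, let $Y_\epsilon\simeq\prod\PP^{\lambda_{ij}-\epsilon_{ij}}$ be the intersection of the hyperplanes with $\epsilon_{ij}=1$. It maps by multiplication to a product of linear subspaces of the $\PP^{n_i}$, and $W$ restricts to a complete linear system on that product. By Lemma~\ref{lem:bertini}, our equations cut out a smooth subscheme $Z_\epsilon\subset Y_\epsilon$ of codimension $e$, possibly empty.

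Let $h_{ij}$ be the hyperplane classes on $Y$, and put $H=\sum D_ih_{ij}$. By adjunction,
\[
\chi(Z_\epsilon)=\int_Y\Bigl(\frac H{1+H}\Bigr)^e\prod_{i,j}h_{ij}^{\epsilon_{ij}}(1+h_{ij})^{\lambda_{ij}+1-\epsilon_{ij}} .
\]
The alternating sum over $\epsilon$ is
\[
\int_Y\Bigl(\frac H{1+H}\Bigr)^e\prod_{i,j}(1+h_{ij})^{\lambda_{ij}}
=T_e\Bigl(\int_Y\exp(zH)\prod_{i,j}(1+h_{ij})^{\lambda_{ij}}\Bigr).
\]
Since $\int_{\PP^\lambda}\exp(zh)(1+h)^\lambda=L_\lambda(z)$, this equals \eqref{eq:young}.
\end{proof}

\begin{proposition}\label{prop:generic}
We have $\sum_{e=1}^Mb_e(\rho)\le\dim\rho\cdot\prod_i(2sD_i+1)^{n_i}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:artin}, $\Hc^i(V_e;\F_\rho)=0$ for $i<M-e$. For $i>M-e$, applying Lemma~\ref{lem:lefschetz} $e$ times shows that this group has the same dimension as $\Hc^{i+2e}(A;\F_\rho)$. By \eqref{eq:isotypic}, $B_c(A,\F_\rho)=\dim\rho^G$. Therefore
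\[
b_e(\rho)\le|\chi_e(\rho)|+\dim\rho .
\]

Let $\Pi=\prod_i(2sD_i+1)^{n_i}$. The polynomials $P_\sigma$ have nonnegative coefficients, and their average is $\prod_iL_{n_i}(D_iz)$ by \eqref{eq:cycle}. Also $|\operatorname{tr}\rho(\sigma)|\le\dim\rho$ and $\sum_e|T_e(z^d)|\le2^{d-1}d!$. Writing $d=d_1+\dots+d_s$, we deduce from Lemma~\ref{lem:euler} that
\[
\sum_e|\chi_e(\rho)|
\le\dim\rho\sum_{d_1,\dots,d_s}\frac{2^{d-1}\,d!}{d_1!\cdots d_s!}\prod_i\binom{n_i}{d_i}D_i^{d_i}
\le\frac{\Pi}2\dim\rho ,
\]
because the multinomial coefficient is at most $s^d$. Finally, $M\le3^M/2\le\Pi/2$.
\end{proof}

\subsection{Proof of \ref*{thm:betti}}\label{sec:proof-betti}

First let $V'\subset A$ be the zero locus of an arbitrary $\mathbf w\in W^e$. We claim that
\begin{equation}\label{eq:middle}
\dim\Hc^{M-e}(V';\F_\rho)\le b_e(\rho).
\end{equation}
Choose a general $\mathbf w'\in W^e$, and let $\mathcal V\subset A\times\Aff^1$ be defined by $(1-\tau)\mathbf w+\tau\mathbf w'=0$. By Lemma~\ref{lem:artin}, the pullback of $\F_\rho[M+1-e]$ lies in ${}^{\mathrm p}D^{\ge0}(\mathcal V)$. All but finitely many fibres have the general Betti numbers, so Lemma~\ref{lem:special} gives \eqref{eq:middle}.

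Now put $d=\dim V=M-m$. By Lemma~\ref{lem:artin}, $\Hc^i(V;\F_\rho)$ vanishes unless $i=d+j$ with $0\le j\le d$. Cut $V$ successively by $j$ general members of $W$, and call the result $V'$. Each cut lowers the dimension. By Lemma~\ref{lem:lefschetz}, $\Hc^{d+j}(V;\F_\rho)$ is therefore a quotient of $\Hc^{d-j}(V';\F_\rho)(-j)$. The variety $V'$ is defined by $m+j$ members of $W$, and $d-j=M-(m+j)$. Thus \eqref{eq:middle} gives
\[
\dim\Hc^{d+j}(V;\F_\rho)\le b_{m+j}(\rho).
\]
Sum over $j$ and apply Proposition~\ref{prop:generic}. \qed

\section{Singular loci of fractional powers}\label{sec:sing}

In this section $c_i=a_i/b$ for $1\le i\le r$, where $2\le b<a_1<\dots<a_r=a<p$ and $b\nmid a_i$. In particular each $c_i$ is nonzero in $\mathbb F_p$. Let $N_1,\dots,N_r\ge n$ be integers.

\subsection{The cone at infinity}

Consider the affine space whose coordinates are the roots $x_\alpha$ of $f\in\Mon_n$ and the roots $y_{i\alpha}$ of $g_i\in\Mon_{N_i}$. For $1\le j\le N_i$, let $\Phi_{ij}$ be the coefficient of $u^j$ in $\un{g_i}-\un f^{c_i}$. It is a form of degree $j$. Let $\Cone$ be the common zero locus of the $\Phi_{ij}$, and let $\Sigma\subset\Cone$ be the locus where their differentials are dependent.

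On $\Cone$, the $g_i$ are polynomial functions of $f$. Hence $\Cone\to\Mon_n$ is finite and surjective, and $\dim\Cone=n$.

\begin{lemma}\label{lem:jacobian}
A point of $\Cone$ lies in $\Sigma$ if and only if there are $A_1,\dots,A_r\in k[t]$, not all zero, such that $\deg A_i<N_i$, each $A_i$ vanishes at the roots of $g_i$, and $\sum c_iA_i$ vanishes at the roots of $f$.
\end{lemma}

\begin{proof}
At a point of $\Cone$ we have, modulo $u^{N_i+1}$,
\begin{align*}
d\bigl(\un{g_i}-\un f^{c_i}\bigr)
&\equiv\un{g_i}\bigl(d\log\un{g_i}-c_i\,d\log\un f\bigr)\\
&=-\un{g_i}\sum_{j\ge1}u^j\Bigl(\sum_\alpha y_{i\alpha}^{j-1}dy_{i\alpha}-c_i\sum_\alpha x_\alpha^{j-1}dx_\alpha\Bigr).
\end{align*}
Multiplication by $\un{g_i}$ is an invertible triangular operation on coefficients. So a relation among the $d\Phi_{ij}$ amounts to a relation
\[
\sum_i\Bigl(\sum_\alpha A_i(y_{i\alpha})\,dy_{i\alpha}-c_i\sum_\alpha A_i(x_\alpha)\,dx_\alpha\Bigr)=0
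\]
with $\deg A_i<N_i$.
\end{proof}

\subsection{One exponent}

Here $r=1$, and we drop the index $i$. Call a pair $(m,m')\ne(0,0)$ of nonnegative integers \emph{null} if $bm'\equiv am\pmod p$. Let $\delta=\delta(c;n,N)$ be the largest number of null pairs, with repetition allowed, whose sum is at most $(n,N)$ in each coordinate.

\begin{lemma}\label{lem:delta}
We have $\delta\le\frac n2+\frac{bN}{2p}$. If $\gcd(a,b)=1$ and $p>ab$, then also $\delta\le\frac nb+\frac{bN}p$.
\end{lemma}

\begin{proof}
For the first bound it suffices to show that every null pair satisfies $\frac m2+\frac{bm'}{2p}\ge1$. This is clear if $m\ge2$. If $m=0$, then $m'\ge p$, and we use $b\ge2$. If $m=1$, then $bm'-a$ is a multiple of $p$ which is nonzero and greater than $-p$, so $bm'>p$.

For the second bound, suppose $m<b$. Then $bm'-am$ is again a nonzero multiple of $p$ greater than $-p$, so $bm'\ge p$. Hence every null pair satisfies $\frac mb+\frac{bm'}p\ge1$.
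\end{proof}

\begin{lemma}\label{lem:strata}
The locus in $\Cone$ where $fg$ has at most $\nu$ distinct roots has dimension at most $\max(\delta,\nu-N)$. In particular, $\dim\Sigma\le\delta$.
\end{lemma}

\begin{proof}
It suffices to treat the locus with exactly $\nu$ distinct roots. Fix a partition of the $n+N$ coordinates into $\nu$ blocks. Consider the points of $\Cone$ at which the coordinates in block $h$ have a common value $z_h$, with $z_1,\dots,z_\nu$ distinct. Suppose that block $h$ contains $m_h$ roots of $f$ and $m_h'$ roots of $g$, and put $w_h=m_h'-cm_h$. The equations become
\begin{equation}\label{eq:stratum}
\prod_h(1-z_hu)^{w_h}\equiv1\pmod{u^{N+1}} .
\end{equation}
The number $w_h$ vanishes in $\mathbb F_p$ exactly when $(m_h,m_h')$ is null. Let $\nu'$ be the number of blocks that are not null.

Suppose $\nu'\ge N$. At a solution, the Jacobian matrix of \eqref{eq:stratum} is $(-w_hz_h^{j-1})_{j,h}$ with $1\le j\le N$. By Vandermonde it has rank $N$, so the dimension is at most $\nu-N$.

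Suppose $\nu'<N$. The logarithmic derivative of \eqref{eq:stratum} with respect to $u$ gives $\sum_hw_hz_h^j=0$ for $1\le j\le N$. By Vandermonde, $z_h=0$ for every block that is not null. There are at most $\delta$ null blocks, so the dimension is at most $\delta$.

Finally, Lemma~\ref{lem:jacobian} shows that $fg$ has fewer than $N$ distinct roots at each point of $\Sigma$.
\end{proof}

\subsection{Several exponents}

We return to general $r$, and let $n\to\infty$ with $N_i=c_in+O(1)$. Put $\eta_0=2^{-a}a^{-3}$ and $\delta_i=\delta(c_i;n,N_i)$. Since $p\ge a+1$, Lemma~\ref{lem:delta} gives, for large $n$,
\begin{equation}\label{eq:delta-i}
\delta_i\le\Bigl(1-\frac1{2a+2}\Bigr)n+O(1)\le(1-\eta_0)n .
\end{equation}

\begin{proposition}\label{prop:several}
For large $n$, we have $\dim\Sigma\le n-\lfloor\eta_0n\rfloor$.
\end{proposition}

Put $F_i=t^{N_i}\un f^{c_i}$, so that $g_i=[F_i]$ on $\Cone$. The idea is as follows. A large component of $\Sigma$ forces a combination of the $F_i/f$ to be close to a polynomial for many $f$. Differentiating with respect to $f$ gives the same conclusion for the $F_i/f^2$, and so on. This becomes impossible once the largest exponent lies between $-1$ and $0$.

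For $1\le i\le r$ and positive integers $j$ and $e<n$, let $\mathrm S(i,j,e)$ be the following statement. There are $v_1,\dots,v_i\in k[t]$ of degree less than $e$, with $v_i\ne0$, such that the closed set
\[
Z=\Bigl\{f\in\Mon_n:\ \deg\Bigl\{\sum_{h\le i}v_hF_hf^{-j}\Bigr\}<e-n\Bigr\}
\]
has dimension at least $n-e$.

\begin{lemma}\label{lem:descent}
If $j<c_i$ and $2e<n$, then $\mathrm S(i,j,e)$ implies $\mathrm S(i,j+1,2e)$.
\end{lemma}

\begin{proof}
Put
\[
\Theta=\sum_{h\le i}v_hF_hf^{-j},\qquad
\Theta'=\sum_{h\le i}(c_h-j)v_hF_hf^{-j-1}.
\]
The set $Z$ is defined by the equations $\operatorname{res}(t^m\Theta)=0$ for $0\le m<n-e$. A tangent vector to $\Mon_n$ is a polynomial $\dot f$ of degree less than $n$. The differential of the $m$-th equation is $\dot f\mapsto\operatorname{res}(t^m\Theta'\dot f)$.

Let $Z_0$ be a component of $Z$ of dimension at least $n-e$. At every $f\in Z_0$, these differentials span a space of dimension at most $e$. So those with $0\le m\le e$ are dependent. This gives a nonzero $w\in k[t]$ of degree at most $e$ with $\operatorname{res}(w\Theta'\dot f)=0$ for all $\dot f$. Equivalently,
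\[
\deg\{w\Theta'\}<-n .
\]

The pairs $(f,w)\in Z_0\times\PP^e$ satisfying this condition form a closed set that maps onto $Z_0$. Its fibre over some $w$ therefore has dimension at least $n-2e$. Fix that $w$, and put $v_h'=(c_h-j)wv_h$. These polynomials have degree less than $2e$. Moreover $v_i'\ne0$, because $0<b(c_i-j)<p$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:several}]
Put $e_0=\lfloor\eta_0n\rfloor$, and suppose that $\Sigma$ has a component of dimension greater than $n-e_0$. Apply Lemma~\ref{lem:strata} to each pair $(f,g_i)$, and use \eqref{eq:delta-i}. On a dense open subset of the component, each $fg_i$ has more than $n+N_i-e_0$ distinct roots. At a point of this subset, the polynomials
\[
E_0=f/\operatorname{rad}f,\qquad E_i=g_i/\operatorname{rad}g_i
\]
have degree less than $e_0$. Put $E=E_0E_1\cdots E_r$.

Take the $A_i$ given by Lemma~\ref{lem:jacobian}. We can write $A_i=U_ig_i/E_i$ with $\deg U_i<\deg E_i$. Put $v_i=c_iU_iE/E_i$. These polynomials are not all zero, and they have degree less than $(r+1)e_0$. Since $\operatorname{rad}f$ divides $\sum c_iA_i$, the polynomial $f$ divides $\sum v_ig_i=E\sum c_iA_i$. Hence $\sum v_iF_i/f$ differs from a polynomial by $\sum v_i\{F_i\}/f$, and so
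\[
\deg\Bigl\{\sum_iv_iF_i/f\Bigr\}<(r+1)e_0-n .
\]
The tuples $(v_i)$ lie in a space of dimension $r(r+1)e_0$. So one fixed nonzero tuple satisfies this inequality on a set of $f$ of dimension at least $n-e_0-r(r+1)e_0$. Let $i$ be the largest index with $v_i\ne0$. We have proved $\mathrm S(i,1,(r+1)^2e_0)$.

Put $J=\lceil c_i\rceil$ and $e=2^{J-1}(r+1)^2e_0$. Each of $J$, $r+1$ and $b$ is at most $a$, so $e\le n/(2b)$. Applying Lemma~\ref{lem:descent} $J-1$ times gives $\mathrm S(i,J,e)$.

Let $v_1,\dots,v_i$ now be the polynomials in this last statement. Since $c_i$ is not an integer, $-1+1/b\le c_i-J\le-1/b$. Hence, for large $n$ and every $f$,
\[
e-n\le N_i-Jn\le\deg(v_iF_if^{-J})<e+N_i-Jn<0 .
\]
For $h<i$ we have $N_i-N_h\ge n/b-O(1)>e$, so the term $v_hF_hf^{-J}$ has strictly smaller degree. Thus $\sum_{h\le i}v_hF_hf^{-J}$ equals its own fractional part and has degree at least $e-n$. The set $Z$ is therefore empty, which contradicts $\mathrm S(i,J,e)$.
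\end{proof}

\section{Counting primes}\label{sec:primes}

We keep the notation of \S\ref{sec:sing}, and put $G=S_n\times\prod_iS_{N_i}$.

\subsection{A general estimate}

\begin{definition}
A morphism $\Mon_n\to\prod_i\Mon_{N_i}$, $f\mapsto(g_i(f))_i$, defined over $\Fq$, is \emph{admissible} if the following holds for all $i$ and all $1\le j\le N_i$: the coefficient of $u^j$ in $\un{g_i(f)}-\un f^{c_i}$ has degree less than $j$ as a polynomial in the roots of $f$.
\end{definition}

\begin{proposition}\label{prop:count}
Let $V$ be the graph of an admissible morphism. Suppose that $\dim\Sigma\le d$ for an integer $d$ with $0\le d\le n-2$. For every representation $\rho$ of $G$,
\[
\Bigl|\sum_{v\in V(\Fq)}F_\rho(v)-q^n\dim\rho^G\Bigr|
\le B_c(V,\F_\rho)\,q^{(n+d+1)/2}.
\]
\end{proposition}

\begin{proof}
The variety $X=\pi^{-1}V$ is finite over $\Mon_n$. It is defined by one equation for each pair $(i,j)$, of the form
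\[
\Phi_{ij}=\text{a polynomial of degree less than }j .
\]
Homogenize these equations with a new variable $z$, and call the resulting projective scheme $\overline X$. Its section by $z=0$ is the projectivization of $\Cone$, which has dimension $n-1$. So $\overline X$ is a complete intersection of dimension $n$.

Let $Z\subset\overline X$ be the closed set where the Jacobian matrix with respect to the root variables does not have full rank. Outside $Z$, the scheme $\overline X$ is smooth and $z=0$ defines a smooth divisor. The section of $Z$ by $z=0$ is the projectivization of $\Sigma$, so $\dim Z\le d$.

By Lemma~\ref{lem:vanishing}, the only nonzero $\Hc^i(X;\Ql)$ with $i>n+d+1$ is $\Hc^{2n}=\Ql(-n)$. The group $G$ acts on it by permuting the irreducible components of $X$. There is only one component, so the action is trivial. The result follows from \eqref{eq:isotypic}, the Grothendieck trace formula, and Deligne's bound on weights \cite{Del}.
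\end{proof}

\subsection{Proof of \ref*{thm:one}}\label{sec:proof-one}

Put $N=\lfloor cn\rfloor$ and $d=\lfloor\kappa n\rfloor$. If $d\ge n-1$, the claimed bound is at least $C^nq^n$, and it follows from the trivial bound $nNq^n$. So assume $d\le n-2$.

For $g\in\Mon_N$, the relation $g=[\beta f^c]$ says that $\un g\equiv\beta\un f^c\pmod{u^{N+1}}$. This defines an admissible morphism. Its graph $V$ is also defined by
\[
\un g^b\equiv\beta^b\un f^a\pmod{u^{N+1}} .
\]
These are $N$ equations, of degree at most $a$ in $f$ and at most $b$ in $g$. Theorem~\ref{thm:betti} gives
\[
B_c(V,\F_\rho)\le\dim\rho\cdot(4a+1)^n(4b+1)^N .
\]

Since $bN\le an$, Lemmas~\ref{lem:delta} and~\ref{lem:strata} give $\dim\Sigma\le d$, for either value of $\kappa$. By \eqref{eq:functions}, each of $\Lambda(g)$, $\Lambda(f)\Lambda(g)$ and $\mu(g)$ is a signed sum of functions $F_\rho$ with $\sum\dim\rho\le2^{n+N}$. The signed sum of the numbers $\dim\rho^G$ is $1$, $1$ and $0$, respectively. The theorem now follows from Proposition~\ref{prop:count}, because
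\[
2^{n+N}(4a+1)^n(4b+1)^N\le C^n. \tag*{\qedsymbol}
\]

\subsection{Proofs of \ref*{thm:tuples} and \ref*{cor:ps}}\label{sec:proof-tuples}

The corollary is the case $r=1$, $\varphi_1(x)=x^c$ of the theorem. Throughout the proof $n$ is large, and $C_1,C_2,C_3$ depend only on $a$.

Multiplying $\varphi_i$ by an element of $\Fq^\times$, we may assume that $\gamma_{i,a_i}$ has leading coefficient $1$. Then
\[
t^{-N_i}\varphi_i(f)=\sum_{j=0}^{a_i}\beta_{ij}\un f^{j/b},
\]
where $\beta_{i,a_i}\in1+u\Fq[\![u]\!]$ and $\beta_{ij}\in u\Fq[\![u]\!]$ for $j<a_i$. So $g_i=[\varphi_i(f)]$ defines an admissible morphism. Let $V$ be its graph.

To obtain equations of bounded degree, put $N=\max N_i$ and introduce an auxiliary polynomial $w\in\Mon_N$. The equations
\begin{equation}\label{eq:auxiliary}
\un w^b\equiv\un f\pmod{u^{N+1}},\qquad
\un{g_i}\equiv\sum_j\beta_{ij}\un w^j\pmod{u^{N_i+1}}
\end{equation}
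define a variety that projects isomorphically onto $V$. There are $N+\sum N_i$ equations, each of degree at most $a$, in $n+N+\sum N_i\le(r+2)an$ variables. Apply Theorem~\ref{thm:betti} with $s=r+2$, letting the extra symmetric group act trivially. This gives $B_c(V,\F_\rho)\le C_1^n\dim\rho$.

Propositions~\ref{prop:several} and~\ref{prop:count}, together with \eqref{eq:functions}, now give
\begin{equation}\label{eq:weighted}
\sum_{f\in\Mon_n(\Fq)}\ \prod_{i=1}^r\Lambda(g_i)=q^n+O\bigl(C_2^nq^{(1-\eta_0/2)n}\bigr),
\end{equation}
and the same formula with an additional factor $\Lambda(f)$.

It remains to discard proper prime powers. At most $nq^{n/2}$ of the $f$ are proper powers. Fix $i$ and a divisor $e\ge2$ of $N_i$. We bound the number of $f$ for which $g_i=h^e$ with $h$ monic.

Suppose first that $e>2N_i/n$. For $j\le n$, the coefficient of $u^j$ in $\un{g_i}$ is $c_if_j$ plus a polynomial in $f_1,\dots,f_{j-1}$. Hence $g_i$ determines $f$, and there are at most $q^{N_i/e}\le q^{n/2}$ such $f$.

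Suppose next that $e\le2N_i/n$, so that $e\le2a$. Substituting $g_i=h^e$ in \eqref{eq:auxiliary} gives a variety $V'$ defined by equations of degree at most $2a$ in at most $(r+2)an$ variables. It is finite over $V$. On $V'$, the product $fg_i$ has at most $n+N_i/2$ distinct roots. In the space of ordered roots, this last condition defines a finite union $L$ of linear subspaces. The points at infinity of $\pi^{-1}V\cap L$ lie in the projectivization of $\Cone\cap L$. By Lemma~\ref{lem:strata} and \eqref{eq:delta-i},
\[
\dim V'\le\dim(\Cone\cap L)\le\max(\delta_i,\,n-N_i/2)\le(1-\eta_0)n .
\]
By \S\ref{sec:series}, $V'$ has at most $(2a)^{(r+2)an}q^{(1-\eta_0)n}$ rational points.

There are $O(n)$ pairs $(i,e)$, and each term of \eqref{eq:weighted}, with or without $\Lambda(f)$, is $O(n^{r+1})$. Therefore
\[
N_1\cdots N_r\cdot\#\{f:g_1,\dots,g_r\text{ are irreducible}\}
=q^n+O\bigl(C_3^nq^{(1-\eta_0/2)n}\bigr).
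\]
The same holds for irreducible $f$, with an additional factor $n$ on the left. We conclude by taking $\eta=\eta_0/4$ and $q_0=C_3^{4/\eta_0}$. \qed

\end{document}
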